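# The spin Hall effect of self-gravitating wave packets in general relativity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact solutions of the Einstein vacuum equations containing a gravitational wave packet of wavelength $\varepsilon$, width $\varepsilon^{1/2}$ and amplitude $\varepsilon^\delta$, for any $0<\delta\le1$. The packet follows an arbitrary null geodesic of a globally hyperbolic vacuum spacetime with non-compact Cauchy hypersurfaces, for any finite time and through any number of conjugate points. We prove that the centroids of its two helicity components are displaced as predicted by the gravitational spin Hall equations with $s=\pm2$. This holds even when the energy of the packet is much larger than its wavelength, so that the packet cannot be treated as a test field.

## 1 Introduction

In geometric optics, a wave of short wavelength follows a null geodesic whatever its polarisation. At the next order in the wavelength, the two circular polarisations are pushed in opposite directions. This is the spin Hall effect. It has been observed for light [2]. Collingbourne, Oancea and Sbierski [1] recently proved it for Gaussian wave packets in an inhomogeneous medium, using the Gaussian beam method [7, 8].

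In general relativity, curvature takes the place of the refractive index. WKB arguments for Maxwell's equations [3] and for linearised gravity [4] lead to the gravitational spin Hall equations. Harte and Oancea [5] identified these as a massless case of the Mathisson–Papapetrou–Dixon equations. If the observer defining the centroid is parallel along the ray, they read
$$\dot x^\alpha=p^\alpha,\qquad \nabla_{\dot x}\,p_\alpha=-\tfrac12R_{\alpha\beta\mu\nu}\,p^\beta S^{\mu\nu}. \tag{1.1}$$
Here $S$ is the area element of the polarisation plane multiplied by the helicity $s$, and $s=\pm2$ for gravitational waves.

All of these works treat the wave as a test field. An actual packet gravitates. Its field, like that of Aichelburg and Sexl [9], becomes singular as the packet shrinks. Moreover, the change it causes in the surrounding spacetime is proportional to its energy, which may far exceed the spin Hall displacement. One must therefore ask whether such packets exist as solutions of the Einstein equations, and whether the effect survives.

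Exact high-frequency vacuum solutions are known in two main settings.

- At the amplitude of Choquet-Bruhat [10], which is proportional to the wavelength, they were constructed by Touati [11], by Luk and Rodnianski [12], and by Huneau and Luk; see the survey [13]. These waves have macroscopic transverse extent.
- The short pulses of Christodoulou [14] have amplitude $\varepsilon^{1/2}$. Klainerman and Rodnianski [15] allowed them to concentrate on the transverse scale $\varepsilon^{1/2}$.

Both settings rely on regular foliations by null hypersurfaces, which break down at conjugate points. For *timelike* geodesics, Hintz [16] has glued small black holes into general vacuum spacetimes. We know of no corresponding theorem for null geodesics.

### 1.1 Discussion of main results

Theorem 3.2 glues a wave packet of amplitude $a=\varepsilon^\delta$ along any null geodesic and yields an exact vacuum metric $g_\varepsilon$ on any prescribed compact set. No symmetry or smallness of the background is assumed. The packet has energy of order $\varepsilon^{2\delta}$ and curvature of order $\varepsilon^{\delta-2}$. For $\delta<1$ its curvature is unbounded in $L^2$, so the bounded $L^2$ curvature theorem [17] does not apply. For $\delta<\frac12$ its amplitude exceeds that of a short pulse and its energy exceeds its wavelength.

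Theorem 3.3 locates the two helicity components of the curvature of $g_\varepsilon$, relative to a null geodesic of $g_\varepsilon$ itself. Their transverse centroids are
$$X^\pm(v)=\varepsilon\,\big(\Xi(v)\pm2\langle\omega^{-1}\rangle\,\Delta(v)\big)+o(\varepsilon). \tag{1.2}$$
The function $\Delta$ solves the linearisation of (1.1) about the geodesic, and $\langle\omega^{-1}\rangle$ is the mean inverse frequency of the rescaled profile. The term $\Xi$ depends on the shape of the packet but not on its helicity. It plays the role of the quadrupole terms in [1]. In particular, a linearly polarised packet splits into two circularly polarised parts within a single exact vacuum spacetime.

The results concern compact regions, and the energy must tend to zero like some positive power of $\varepsilon$. Packets of fixed energy are not treated.

### 1.2 Overview of the proof

The Penrose limit [18, 19] magnifies a neighbourhood of a null geodesic into a plane wave. We apply it at all scales simultaneously. Let $\rho$ be the parabolic distance from the geodesic, regularised at $\varepsilon^{1/2}$. Then $\rho^{-2}g$ has uniformly bounded geometry. In this geometry the packet is a perturbation of size $a$, and its self-field has size $a^2$ up to logarithms. The proof has three parts.

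First, we solve the linearised Einstein equations with sources concentrated at the geodesic, losing only logarithms. A solution with vanishing initial data would in general develop a sharp front along the whole light cone. We construct a solution that stays uniformly smooth away from the geodesic. Iteration then gives approximate solutions to any order in $a$.

Second, we show that causal curves have length $O(|\log\varepsilon|)$ in the rescaled geometry. An ordinary energy estimate therefore loses only a fixed power of $\varepsilon$. A similar length bound gives a polynomial estimate for the constraint equations. The accuracy of the approximate solution absorbs both losses.

Third, the nonlinear corrections have relative size $a$, which may be far larger than the relative size $\varepsilon^{1/2}$ of the spin Hall effect. However, the Penrose limit is invariant under rotation by $\pi$ about the ray. The leading nonlinear corrections inherit this symmetry and so do not move the centroid.

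Several ingredients have precedents. Correcting a formal solution, and recentring it by a Jacobi equation, follows the pattern of [16]. Penrose limits were used for linear waves at caustics in [20], and parabolic blow-ups for short pulses in [21]. The class $J$ below is related to Hermite distributions [22]. Our time function resembles Alinhac's ghost weight [23], and the constraints are solved by the adjoint method used in [24].

### 1.3 Outline of the paper

Section 2 introduces the geometry and Section 3 states the results. Approximate solutions are built in Section 4 and exact initial data in Section 5. Section 6 contains the energy estimate, and Section 7 completes the proofs. Appendix A contains two lemmas on symbols.

## 2 Preliminaries

### 2.1 Notation and conventions

- $(M,g)$ is a smooth, connected, four-dimensional, globally hyperbolic spacetime with $\mathrm{Ric}(g)=0$ and non-compact Cauchy hypersurfaces. The signature is $(-+++)$.
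- $R(W,Z,X,Y)=g(\nabla_X\nabla_YZ-\nabla_Y\nabla_XZ-\nabla_{[X,Y]}Z,\,W)$.
- $\gamma:\mathcal I\to M$ is an inextendible, future-directed, affinely parametrised null geodesic, with $0\in\mathcal I$.
- $0<\varepsilon\le\frac12$ and $\lambda=\varepsilon^{1/2}$. Estimates are uniform in $\varepsilon$ and locally uniform on $M$.
- A subscript $*$ allows the loss of a fixed power of $|\log\varepsilon|$, as in $O_*(1)$.

### 2.2 Fermi coordinates and the Penrose limit

Choose a parallel frame $\ell=\dot\gamma,\ n,\ e_1,\ e_2$ along $\gamma$ with $g(\ell,n)=-1$, $g(e_A,e_B)=\delta_{AB}$, and all other products zero. Put $m=(e_1+ie_2)/\sqrt2$ and
$$Q_{AB}=R(e_A,\ell,e_B,\ell),\qquad F_A=-R(e_A,\ell,e_1,e_2),\qquad b_A=R(n,\ell,e_A,\ell).$$
The map $(v,u,y)\mapsto\exp_{\gamma(v)}(un+y^Ae_A)$ defines *Fermi coordinates* near $\gamma$. Parallel transport along the radial geodesics extends the frame to the *Fermi frame*. On $\gamma$ we have $g=-2\,du\,dv+|dy|^2$, and the Christoffel symbols vanish.

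Assign the weights $0,2,1$ to $v,u,y$. Write $\langle\alpha\rangle$ for the weight of a multi-index, and $\langle I\rangle$ for that of a product $dx^I$ of coordinate differentials. Define
$$\sigma_\lambda(v,U,Y)=(v,\lambda^2U,\lambda Y),\qquad g_\lambda=\lambda^{-2}\sigma_\lambda^*g .$$
The family $g_\lambda$ is smooth through $\lambda=0$, and its Taylor coefficients in $\lambda$ are polynomial in $(U,Y)$. Its limit is the vacuum plane wave [19]
$$g_0=-2\,dU\,dv+|dY|^2-Q_{AB}(v)Y^AY^B\,dv^2 .$$
The vector field $\partial_U$ is parallel for $g_0$, and the scalar wave operator is
$$\Box_0=-2\partial_U\partial_v+\Delta_Y+Q_{AB}Y^AY^B\partial_U^2. \tag{2.1}$$
Since $\sigma_\lambda^*g_0=\lambda^2g_0$, we use the same notation in the variables $(u,y)$.

The map $\iota=\sigma_{-1}$ is the rotation $y\mapsto-y$, and $\iota^*g_\lambda=g_{-\lambda}$. We call a tensor $h$ even or odd if $\iota^*h=\pm h$. Fix an even cutoff $\chi$, supported in the Fermi chart and equal to $1$ near $\gamma$.

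### 2.3 The rescaled geometry

Near $\gamma$ set
$$\rho=(\varepsilon^2+u^2+|y|^4)^{1/4},\qquad \mathfrak e=dv^2+\rho^{-2}|dy|^2+\rho^{-4}du^2 .$$
Extend these to a positive function and a Riemannian metric which, together with their inverses, are uniformly smooth away from $\gamma$. Let $D$ be the connection of $\mathfrak e$. Since $|\partial^\alpha\rho|\lesssim\rho^{1-\langle\alpha\rangle}$, the curvature of $\mathfrak e$ and the form $d\log\rho$ are bounded with all their $D$-derivatives.

A family $h$ of smooth covariant tensor fields belongs to $\mathcal A^p$ if $|D^jh|_{\mathfrak e}\lesssim\rho^p$ for all $j$. Equivalently, $h$ is bounded in $C^\infty$ away from $\gamma$, and near $\gamma$
$$|\partial^\alpha h_I|\lesssim\rho^{\,p-\langle I\rangle-\langle\alpha\rangle}.$$
We write $h\in\mathcal A^p_{\rm ev}$ if in addition $\chi(h-\iota^*h)\in\mathcal A^{p+1}$.

We have $g\in\mathcal A^2_{\rm ev}$ and $\chi(g-g_0)\in\mathcal A^3$. In the coframe
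$$\theta^0=dv,\qquad\theta^A=\rho^{-1}dy^A,\qquad\theta^3=\rho^{-2}\big(du+\tfrac12Q_{AB}y^Ay^B\,dv\big),$$
which is uniformly equivalent to an $\mathfrak e$-orthonormal one,
$$\rho^{-2}g_0=-2\theta^0\theta^3+(\theta^1)^2+(\theta^2)^2. \tag{2.2}$$
Thus $\rho^{-2}g$ is uniformly non-degenerate with respect to $\mathfrak e$. There is a future-directed vector field $T$ with $T$ and $DT$ bounded and $\rho^{-2}g(T,T)\le-c<0$. Close to $\gamma$ one can take $T=\partial_v+A\rho^2\partial_u$ with $A$ large.

Suppose $h\in\mathcal A^2$ and $\rho^{-2}h$ is small. The connection of $g+h$ and its curvature of type $(1,3)$ are invariant under constant rescalings of the metric. Hence the curvature, and the difference between this connection and $D$, are bounded with all $D$-derivatives. In particular $\mathrm{Ein}(g+h)\in\mathcal A^0$.

### 2.4 The linearised Einstein equations

Let $E$ be the linearisation of the Einstein tensor at $g$, and let $B$ be the divergence. Write $\bar h=h-\frac12(\mathrm{tr}\,h)g$ and $Pk_{\alpha\beta}=\Box k_{\alpha\beta}+2R_{\alpha\mu\beta\nu}k^{\mu\nu}$. Then
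$$2Eh=-P\bar h+2\nabla_{(\alpha}W_{\beta)}-g\,BW\quad\text{with }W=B\bar h,\qquad BE=0,\qquad BP=\Box B. \tag{2.3}$$
The corresponding operators of $g_\lambda$ are written $E_\lambda=E_0+\lambda E_1+\dots$, and likewise for $B$ and $P$. We use the following result.

**Theorem 2.1** (Hintz [25, Theorem 3.4]). *For every smooth symmetric 2-tensor $f$ on $M$ with $Bf=0$, there is a smooth symmetric $h$ with $Eh=f$.*

If $f$ ranges over a bounded subset of $C^\infty(M)$, then $h$ can be chosen in a bounded subset. Indeed, bounded subsets of $C^\infty(M)$ are relatively compact, and compact sets lift under continuous linear surjections of Fréchet spaces.

## 3 Main results

Fix $0<\omega_0<\omega_1$. Let $\mathcal P$ consist of the functions, or tensors, on $\mathcal I\times\mathbb R^3$ which are smooth in $v$ with values in the Schwartz space of $(U,Y)$, and whose $U$-frequencies have modulus in $[\omega_0,\omega_1]$. Differential operators with coefficients polynomial in $(U,Y)$ preserve $\mathcal P$.

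A *profile* is a Schwartz function
$$\varphi(U,Y)=\int_{\omega_0}^{\omega_1}e^{-i\omega U}\varphi_\omega(Y)\,d\omega$$
which is even in $Y$. For $\varphi\neq0$ put
$$\langle\omega^{-1}\rangle_\varphi=\frac{\int\omega^{-1}\|\varphi_\omega\|_{L^2}^2\,d\omega}{\int\|\varphi_\omega\|_{L^2}^2\,d\omega}.$$

**Definition 3.1.** A *wave packet* with profiles $\varphi_+,\varphi_-$ is a family
$$h_\varepsilon=\chi\,\varepsilon\,(\sigma_\lambda^{-1})^*(H_0+\lambda H_1),$$
where $H_0,H_1\in\mathcal P$ are real symmetric 2-tensors with the following properties.

1. $H_0$ is even, $H_1$ is odd, $E_0H_0=0$, and $E_0H_1+E_1H_0=0$.
2. Let $\dot R$ be the linearisation of the curvature tensor at $g_\lambda$ in the direction $H_0+\lambda H_1$. In the Fermi frame of $g_\lambda$, expand
$$\dot R(n,\bar m,n,\bar m)=\Psi_0+\lambda\Psi_1+O(\lambda^2). \tag{3.1}$$
Then $\Psi_0=\varphi_++\overline{\varphi_-}$ and $\Psi_1=0$ at $v=0$.

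Here $\Psi_0,\Psi_1\in\mathcal P$, with $\Psi_0$ even and $\Psi_1$ odd. The profile $\varphi_\pm$ describes the component of helicity $\pm2$. Every pair of profiles is attained (Lemma 4.2).

**Theorem 3.2** (Gluing along a null geodesic). *Let $h_\varepsilon$ be a wave packet, let $0<\delta\le1$, and put $a=\varepsilon^\delta$. Let $K\subset M$ be compact and $k\in\mathbb N$. For all sufficiently small $\varepsilon$ there is a smooth Lorentzian metric*
$$g_\varepsilon=g+a\,h_\varepsilon+a^2r_\varepsilon$$
*on a fixed neighbourhood of $K$ such that $\mathrm{Ric}(g_\varepsilon)=0$ and, for $0\le j\le k$,*
$$|D^jr_\varepsilon|_{\mathfrak e}=O_*(\rho^2),\qquad |D^j(r_\varepsilon-\iota^*r_\varepsilon)|_{\mathfrak e}=O_*(\rho^3). \tag{3.2}$$
*The second estimate is asserted near $\gamma$. The neighbourhood lies in the Cauchy development of smooth vacuum initial data.*

In particular, $g_\varepsilon=g+O_*(a^2)$ in $C^k$ away from $\gamma$.

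When $a^2\gg\varepsilon$, the change in the ambient metric can move geodesics by much more than $\varepsilon$. We therefore measure position using $g_\varepsilon$ itself. At the point $\gamma(0)$, apply the endomorphism $(g^{-1}g_\varepsilon)^{-1/2}$, defined by its power series, to $(\ell,n,e_1,e_2)$. This gives a null frame for $g_\varepsilon$. Let $\gamma_\varepsilon$ be the null geodesic of $g_\varepsilon$ generated by its first vector. In the resulting Fermi coordinates and Fermi frame of $g_\varepsilon$, set
$$\Psi_\varepsilon(v,u,y)=R[g_\varepsilon](n,\bar m,n,\bar m).$$
Up to a constant, $|\Psi_\varepsilon|^2$ is the Bel–Robinson density in the direction $n$.

Choose a real $\varpi\in C_c^\infty(\mathbb R^3)$ which is even in $Y$ and equal to $1$ near the origin. It defines an aperture $\varpi_R=\varpi\big(u/(R\varepsilon),\,y/(R\lambda)\big)$ of $R$ times the size of the packet. Let $\Pi$ be the $L^2$ projection onto the frequencies $e^{-i\omega u}$ with $\omega>0$. The two helicity components and their centroids are
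$$\Psi^+=\Pi(\varpi_R\Psi_\varepsilon),\qquad\Psi^-=\Pi(\varpi_R\overline{\Psi_\varepsilon}),\qquad X^\pm_{\varepsilon,R}(v)=\frac{\int y\,|\Psi^\pm|^2\,du\,dy}{\int|\Psi^\pm|^2\,du\,dy}.$$
For each fixed large $R$ and small $\varepsilon$, the centroid $X^\pm_{\varepsilon,R}$ is well defined if $\varphi_\pm\ne0$.

**Theorem 3.3** (Nonlinear spin Hall effect). *In Theorem 3.2, let $k\ge8$ and let $K$ contain $\gamma([0,v_1])$ in its interior. Let $\Delta$ solve*
$$\Delta_A''+R(e_A,\ell,e_B,\ell)\,\Delta_B=-R(e_A,\ell,e_1,e_2),\qquad\Delta(0)=\Delta'(0)=0. \tag{3.3}$$
*For each sign with $\varphi_\pm\neq0$,*
$$\lim_{R\to\infty}\ \limsup_{\varepsilon\to0}\ \sup_{0\le v\le v_1}\Big|\,\varepsilon^{-1}X^\pm_{\varepsilon,R}(v)-\Xi_{\varphi_\pm}(v)\mp2\langle\omega^{-1}\rangle_{\varphi_\pm}\Delta(v)\Big|=0 .$$
*The function $\Xi_\varphi$, given by (7.6), depends only on the background and on $\varphi$. It is independent of the helicity and of $\delta$.*

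A diagonal argument gives (1.2) for an aperture $R(\varepsilon)$ tending to infinity sufficiently slowly. If $p=(\omega/\varepsilon)\ell$ and $S^{12}=s$, then (1.1) gives the transverse displacement $s\varepsilon\Delta/\omega$ at first order. The theorem thus confirms (1.1) with $s=\pm2$.

For a linearly polarised packet, $\varphi_+=\varphi_-=\varphi$, the shape terms cancel:
$$X^+-X^-=4\varepsilon\,\langle\omega^{-1}\rangle_\varphi\,\Delta+o(\varepsilon).$$
The function $\Delta$ vanishes identically only if $R(e_A,\ell,e_1,e_2)$ does.

**Example 3.4.** Consider an equatorial ray of unit energy and impact parameter $L\neq0$ in Schwarzschild of mass $\mathsf M$. Take $e_2$ normal to the orbital plane, and take $e_1$ orthogonal to the static observer at $v=0$, where $r=r_0$ and $\phi=0$. Then
$$e_1=\frac rL\Big(\frac{\dot r}{1-2\mathsf M/r}\,\partial_t+\partial_r\Big)-\frac{v+r_0\dot r_0}{L}\,\ell,\qquad Q_{22}=\frac{3\mathsf ML^2}{r^5},\qquad F_2=-\frac{3\mathsf ML\,(v+r_0\dot r_0)}{r^5}.$$
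Hence $\Delta_1=0$ and
$$\Delta_2=\frac{\dot r_0\,r\cos\phi-r_0\dot r_0-v}{L}+\Big(1-\frac{2\mathsf M}{r_0}\Big)\frac{r\sin\phi}{r_0}\not\equiv0 .$$
The two helicities separate across the orbital plane. Explicit solutions of the ray equations on more general black holes are given in [6].

## 4 The approximate solutions

### 4.1 Linearised gravity on the plane wave

**Lemma 4.1.**

(a) *Order tensor components by $\langle I\rangle$. Then $P_0$, and the wave operator of $g_0$ on 1-forms, equal $\Box_0$ plus a strictly triangular operator.*

(b) *Let $n^\flat=-dv$. Whenever $\partial_U$ can be inverted, define for a 1-form $W$*
$$\mathcal TW=n^\flat\otimes Z+Z\otimes n^\flat-(\partial_U^{-1}B_0Z)\,n^\flat\otimes n^\flat,\qquad Z=\partial_U^{-1}W.$$
*Then $B_0\mathcal TW=W$ and $P_0\mathcal TW=\mathcal T\Box W$.*

*Proof.* (a) By scaling, the entry of $P_0$ taking the component $I'$ to the component $I$ has weight $\langle I'\rangle-\langle I\rangle-2$. The difference $P_0-\Box_0$ has first order and polynomial coefficients, and its first-order coefficients vanish on $\gamma$. Each of its terms therefore has weight at least $-1$, which forces $\langle I'\rangle>\langle I\rangle$. The same argument applies to 1-forms.

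(b) Since $n^\flat$ is parallel, the three terms of $\mathcal TW$ have divergences $W$, $(B_0Z)n^\flat$ and $-(B_0Z)n^\flat$. The curvature annihilates $n^\flat$, and $\Box$ commutes with $\partial_U$ and with the divergence. This gives the second identity. ∎

At frequency $e^{-i\omega U}$, the equation $\Box_0\psi=0$ becomes
$$i\partial_v\psi=-\frac1{2\omega}\Delta_Y\psi+\frac\omega2\,Q_{AB}Y^AY^B\psi. \tag{4.1}$$
The propagator of a quadratic Hamiltonian is unitary, preserves the Schwartz space, and depends smoothly on parameters. This is true for all $v$, regardless of conjugate points. Hence $\Box_0\psi=f$, and by (a) also $P_0k=f$, is uniquely solvable in $\mathcal P$ with prescribed values at $v=0$.

**Lemma 4.2.** *Every pair of profiles is attained by a wave packet. For every wave packet, $h_\varepsilon\in\mathcal A^2_{\rm ev}$ and $Eh_\varepsilon\in\varepsilon\mathcal A^0_{\rm ev}$.*

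*Proof.* Let $f\in\mathcal P$ satisfy $B_0f=0$. Solve $P_0k=-2f$ with any data at $v=0$, and define $H$ by $\bar H=k-\mathcal TB_0k$. By (2.3) and Lemma 4.1, $\Box B_0k=0$, $P_0\bar H=-2f$ and $B_0\bar H=0$. Thus $E_0H=f$.

The frame $(\partial_U,\partial_Y)$ is parallel along the leaves $v=\text{const}$. So at $g_0$, with $\partial_{\bar m}=\bar m^A\partial_{Y^A}$,
$$\dot R(n,\bar m,n,\bar m)=-\tfrac12\partial_U^2H(\bar m,\bar m)+\partial_U\partial_{\bar m}H(n,\bar m)-\tfrac12\partial_{\bar m}^2H(n,n).$$
Multiples of $g_0$ and terms containing $dv$ do not contribute. For the data $k=\psi\,m^\flat\otimes m^\flat+\text{c.c.}$, this component equals $-\frac12\partial_U^2\psi$ at $v=0$. It can therefore be prescribed freely.

Apply this with $f=0$ and take the even part to obtain $H_0$. Next, $E_1H_0$ is odd and $B_0E_1H_0=-B_1E_0H_0=0$. So there is an odd $H_1$ with $E_0H_1=-E_1H_0$. Adding an odd homogeneous solution makes $\Psi_1$ vanish at $v=0$.

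Finally, $\lambda^{-2}E_\lambda(H_0+\lambda H_1)$ is smooth in $\lambda$, and $\iota^*$ acts on it by $\lambda\mapsto-\lambda$. It decreases rapidly in $(U,Y)$, uniformly on the support of the cutoff. Derivatives of $\chi$ contribute $O(\varepsilon^\infty)$. Since $\rho=\lambda(1+U^2+|Y|^4)^{1/4}$, the stated bounds follow. ∎

### 4.2 Sources concentrated at the geodesic

**Proposition 4.3.** *If $f\in\mathcal A^0_{\rm ev}$ is symmetric and $Bf=0$, then $Eh=f$ has a solution $h\in|\log\varepsilon|^2\mathcal A^2_{\rm ev}$.*

The proof uses symbol classes. Let $(\mu,\eta)$ be the Fourier variables dual to $(u,y)$, and put $\Lambda=(1+\mu^2+|\eta|^4)^{1/4}$. A family of functions on $\mathcal I\times\mathbb R^3$ belongs to $S^p$ if
$$|\partial_v^i\partial_\mu^j\partial_\eta^\beta\hat\psi|\lesssim\Lambda^{-p-4-2j-|\beta|}(1+\lambda\Lambda)^{-N}\qquad\text{for all }i,j,\beta,N. \tag{4.2}$$
Thus $S^\infty=\bigcap_pS^p$ consists of bounded families of Schwartz functions. Let $J^p\subset S^p$ consist of those $\psi$ for which every $\partial_\mu^j\hat\psi|_{\mu=0}$ is a bounded family of Schwartz functions of $\eta$. Put $J=\bigcup_pJ^p$. A tensor belongs to $S^p$ if $h_I\in S^{p-\langle I\rangle}$ for all $I$, and likewise for $J^p$.

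Multiplication by $y$ or $u$ raises $p$ by $1$ or $2$, and differentiation in $y$ or $u$ lowers it by the same amount. Multiplication by a smooth function compactly supported in $(u,y)$ preserves $S^p$, since it acts on $\hat\psi$ by convolution with a Schwartz function. Elements of $S^p$ are uniformly smooth away from $\gamma$ (Lemma A.1). After inserting $\chi$, the operators $E$ and $B$ therefore act modulo $S^\infty$, and Taylor expansion of their coefficients gives
$$E,B:S^p\to S^{p-2},\qquad E-E_0,\ B-B_0:S^p\to S^{p-1}. \tag{4.3}$$
The operators of $g_0$ preserve $J$, because their coefficients are polynomial in $y$ and independent of $u$. Asymptotic sums exist in $S^p$ by the usual cutoff construction, with cutoffs independent of $\varepsilon$.

Lemma A.2 establishes three facts about functions:

- **(S1)** $\Box_0:S^{p+2}\to S^p$ is surjective modulo $S^\infty$.
- **(S2)** If $\psi\in S^{p+2}$ and $\Box_0\psi\in J+S^{p+1}$, then $\psi\in J^{p+2}+S^{p+3}$.
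- **(S3)** $\partial_u:J^{p+2}\to J^p$ is invertible modulo $S^\infty$.

By Lemma 4.1(a) and induction over the components, (S1) and (S2) also hold for $P_0$ and for $\Box$ on 1-forms.

*Proof of Proposition 4.3.* In Steps 1–3 we work modulo $S^\infty$.

**Step 1: the model problem.** Suppose $f\in S^p$ and $B_0f\in S^{p-1}$. We claim that there is $h\in S^{p+2}$ with $E_0h-f\in S^{p+1}$.

By (S1), choose $k\in S^{p+2}$ with $P_0k=-2f$. Then $W=B_0k\in S^p$ satisfies $\Box W=-2B_0f\in S^{p-1}$. By (S2),
$$W=W'+W'',\qquad W'\in J^p,\quad W''\in S^{p+1}.$$
It follows that $\Box W'\in J\cap S^{p-1}=J^{p-1}$. By (S3), $\mathcal T$ maps $J^p$ to $J^{p+2}$. Set $\bar h=k-\mathcal TW'$. Then
$$P_0\bar h+2f=-\mathcal T\Box W'\in S^{p+1},\qquad B_0\bar h=W''\in S^{p+1}.$$
The claim follows from (2.3).

**Step 2: the parametrix.** Suppose $f\in S^p$ and $Bf=0$. By (4.3), Step 1 applies and gives $h_0\in S^{p+2}$ with $f-Eh_0\in S^{p+1}$. This error is again divergence-free, so we can repeat the step. An asymptotic sum gives $h\in S^{p+2}$ with $Eh=f$.

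**Step 3: parity.** Suppose in addition that $p=0$ and $f-\iota^*f\in S^1$. Let $h_e$ be the even part of the solution from Step 2. Since $E_0$ commutes with $\iota^*$, we have $f-Eh_e\in S^1$. Step 2 removes this error with a correction in $S^3$. We obtain $h^S\in S^2$ with $Eh^S=f$ and $h^S-\iota^*h^S\in S^3$.

**Step 4: the smooth remainder.** Now let $f$ be as in the proposition, divided by $|\log\varepsilon|$. By Lemma A.1(a), Step 3 applies to $\chi f$. The tensor $f-E(\chi h^S)$ is exactly divergence-free and is bounded in $C^\infty(M)$. Theorem 2.1 removes it with a correction bounded in $C^\infty(M)$. We now have an exact solution $h$, uniformly smooth away from $\gamma$, with $\chi h\in S^2$ and $\chi(h-\iota^*h)\in S^3$.

**Step 5: recentring.** The Taylor coefficients of $h$ on $\gamma$ of total weight less than $2$ are $h_{vv}$, $h_{vA}$ and $\partial_Ah_{vv}$. By Lemma A.1(b) they are bounded with all $v$-derivatives. We remove them by adding $\mathcal L_Xg$, where
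$$X^\flat=\chi\,\big((\alpha(v)+\beta_A(v)y^A)\,dv+\xi_A(v)\,dy^A\big).$$
The conditions on $\gamma$ are
$$2\alpha'=-h_{vv},\qquad\beta_A+\xi_A'=-h_{vA},\qquad2\beta_A'-2(\partial_A\Gamma^v_{vv})\alpha-2(\partial_A\Gamma^B_{vv})\xi_B=-\partial_Ah_{vv}.$$
This linear system of ODEs has a solution bounded in $C^\infty(\mathcal I)$, and $E\mathcal L_Xg=0$.

Lemma A.1(b) now gives $h\in|\log\varepsilon|\mathcal A^2$. The odd part of $h$ has only Taylor coefficients of odd weight, and those of weight $1$ vanish. It therefore lies in $|\log\varepsilon|\mathcal A^3$ near $\gamma$. ∎

### 4.3 Construction theorem

**Theorem 4.4.** *For every $N$ there is a family $\hat g=g+ah_\varepsilon+a^2\hat r$ with $\hat r\in\mathcal A^2_{{\rm ev},*}$ such that, on each compact set and for small $\varepsilon$, $\mathrm{Ric}(\hat g)\in\varepsilon^N\mathcal A^0$.*

*Proof.* By Lemma 4.2 and Proposition 4.3, there is an exact solution $h^{(1)}\in h_\varepsilon+\varepsilon\mathcal A^2_{{\rm ev},*}$ of $Eh^{(1)}=0$. Treat $a$ as an independent parameter. Suppose that $h^{(1)},\dots,h^{(j)}\in\mathcal A^2_{{\rm ev},*}$ have been chosen so that
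$$\mathrm{Ein}\Big(g+\sum_{i\le j}a^ih^{(i)}\Big)=a^{j+1}f^{(j+1)}+O(a^{j+2}).$$
The Bianchi identity gives $Bf^{(j+1)}=0$.

The tensor $f^{(j+1)}$ is a natural polynomial expression in $g$, $g^{-1}$, the $h^{(i)}$ and their derivatives. It is invariant under a common constant rescaling of $g$ and the $h^{(i)}$, so it lies in $\mathcal A^0_*$. Pulling back by $\iota$ changes each of $g,h^{(i)}$ by an element of $\mathcal A^3_*$. Hence $f^{(j+1)}\in\mathcal A^0_{{\rm ev},*}$, and Proposition 4.3 provides $h^{(j+1)}$ with $Eh^{(j+1)}=-f^{(j+1)}$.

Stop when $(j+1)\delta>N$ and set $a=\varepsilon^\delta$. Taylor's formula in $a$ bounds the Einstein tensor in $a^{j+1}\mathcal A^0_*\subset\varepsilon^N\mathcal A^0$. Since $\varepsilon\le a$, the term $a(h^{(1)}-h_\varepsilon)$ can be included in $a^2\hat r$. ∎

## 5 Construction of initial data

We first reduce to a spatially closed slab. By [26], $M=\mathbb R\times\Sigma$ splits orthogonally with a Cauchy temporal function $t$. Choose $t_0,t_1$ with $K\subset\{t_0+1<t<t_1-1\}$, and work in the slab $t_0-1\le t\le t_1+1$.

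Let $K'$ be a compact neighbourhood of the union of $K$ and the part of $\gamma$ in the slab. Choose compact connected smooth domains $S'\subset\operatorname{int}S\subset\Sigma$ such that
$$J^-(K')\cap\{t\ge t_0-1\}\subset\mathbb R\times\operatorname{int}S'. \tag{5.1}$$
By doubling, embed a neighbourhood of $S$ in a closed connected manifold $\tilde\Sigma$. Extend $g$, $\rho$, $\mathfrak e$ and $T$, keeping $t$ temporal and $\partial_t$ timelike. Cut off $\hat g-g$ outside $S$. Then $\mathrm{Ric}(\hat g)=O(\varepsilon^N)$ over $S$, and $\hat g$ is uniformly smooth elsewhere.

Fix $\zeta\in C_c^\infty(\operatorname{int}S)$ equal to $1$ near $S'$. Fix also $\zeta_1\in C_c^\infty(\tilde\Sigma\setminus S)$ equal to $1$ near the closure of a non-empty open set $\mathcal O$.

We call a quantity *tame* if it is $O(\varepsilon^{-C})$ with $C$ **independent of $N$**. The required smallness of $\varepsilon$ may depend on $N$. For each $N$ we have $\rho^{-2}(\hat g-g)\to0$ with all $D$-derivatives, so the bounds on the geometry of $\hat g$ used below are independent of $N$.

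### 5.1 A time function of logarithmic range

**Lemma 5.1.** *There are constants $c,\kappa>0$ and smooth functions $\tau=\tau_\varepsilon$ on the slab, with tame derivatives of each order, such that*
$$\Big|\frac{\tau}{\kappa|\log\varepsilon|}-t\Big|\le\frac12$$
*and the following hold for small $\varepsilon$.*

(a) *If $|g'-g|_{\mathfrak e}\le|\log\varepsilon|^{-2}\rho^2$, then $Z\tau\ge c|Z|_{\mathfrak e}$ for every future-directed $g'$-causal vector $Z$.*

(b) *The hypersurface $\Sigma_0=\{\tau=\kappa|\log\varepsilon|\,t_0\}$ equals $\{t=t_0\}$ outside a fixed tube around $\gamma$ contained in $K'$. Each of its points can be joined to $\mathcal O$ by a curve in $\Sigma_0$ of $\mathfrak e$-length $O(|\log\varepsilon|)$.*

*Proof.* Let $A=1+\sup\|Q\|$, the supremum being taken over the part of $\gamma$ in $K'$. For a parameter value $v_j$, put
$$u_j=u+A(v-v_j)\rho^2 .$$
Then
$$\rho^{-2}du_j=\theta^3+\big(A-\tfrac12\rho^{-2}Q_{AB}y^Ay^B\big)\theta^0+2A(v-v_j)\,d\log\rho .$$
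By (2.2), a future-directed $g_0$-causal vector satisfies $\theta^0(Z),\theta^3(Z)\ge0$ and $|Z|_{\mathfrak e}\approx\theta^0(Z)+\theta^3(Z)$. Hence
$$Zu_j\ge c\rho^2|Z|_{\mathfrak e}\qquad\text{for }|v-v_j|\le\sigma,$$
where $\sigma<1/(2A)$ is small and fixed. The form $\rho^{-2}du_j$ is bounded, so this inequality is stable under small perturbations of $\rho^{-2}g_0$. With a smaller $c$, it holds for $g'$-causal vectors in a fixed thin tube $\{|u|\le r^2,\ |y|\le r\}$.

Put $f_j=\operatorname{arsinh}(u_j/\varepsilon)$. Since $\varepsilon+|u_j|\lesssim\rho^2$, on the same set we have
$$Zf_j\ge c|Z|_{\mathfrak e},\qquad|f_j|\lesssim|\log\varepsilon|. \tag{5.2}$$

Choose finitely many $v_j$ and a partition of unity $\chi_j(t)$, with $\chi_1=1$ near $t_0$. After shrinking $r$, we may assume that $|v-v_j|\le\sigma$ on $\operatorname{supp}\chi_j$ within the tube. Let $0\le\chi_0(u,y)\le1$ be supported inside the tube and equal to $1$ near $\gamma$. Define
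$$\tau=\kappa|\log\varepsilon|\,t+\chi_0\sum_j\chi_j(t)f_j .$$
For large $\kappa$ the bound on $\tau$ holds, and
$$Z\tau=\kappa'\,Zt+\chi_0\sum_j\chi_j\,Zf_j+(Z\chi_0)\sum_j\chi_jf_j,\qquad\tfrac12\le\frac{\kappa'}{\kappa|\log\varepsilon|}\le2 .$$

The vector $Z+C|\log\varepsilon|^{-2}|Z|_{\mathfrak e}\,T$ is $g$-causal for a fixed $C$. Therefore $Zt\ge-C'|\log\varepsilon|^{-2}|Z|_{\mathfrak e}$. Where $\chi_0=1$, this and (5.2) prove (a). Elsewhere $\rho$ is bounded below, so $Zt\ge c|Z|_{\mathfrak e}$, and the first term dominates the last for large $\kappa$.

For (b), take $\kappa$ so large that $\chi_1=1$ near $\Sigma_0$. In the tube, $\partial_ut$ and $\partial_vt$ have positive lower bounds, while $\partial_uu_1>0$ and $\partial_vu_1>0$. Thus $\partial_u\tau,\partial_v\tau>0$ for large $\kappa$. On each curve $\Sigma_0\cap\{y=\text{const}\}$, the coordinate $v$ is consequently a decreasing function of $u$. Following this curve to the boundary of the tube takes length at most
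$$\int|dv|+\int\rho^{-2}du\lesssim|\log\varepsilon|.$$
The rest of $\Sigma_0$ is the complement of a fixed 3-cell in $\{t=t_0\}$. It is connected and has bounded diameter. ∎

Let $\Sigma_s$ be the level set on which $\tau$ exceeds its value on $\Sigma_0$ by $s$, for
$$0\le s\le s_1:=\kappa(t_1-t_0)|\log\varepsilon|.$$
These slices are graphs over $\tilde\Sigma$, and their union contains a fixed neighbourhood of $K$. By (a), the form $d\tau$ is timelike for $\rho^{-2}g'$, with norm bounded away from zero. In fixed coordinates on $\tilde\Sigma$, the data $\hat z=(\hat q,\hat{\mathsf k})$ induced by $\hat g$ on $\Sigma_0$ therefore have tame derivatives of each order, and $\hat q^{-1}$ is tame. All Sobolev norms below refer to a fixed metric on $\tilde\Sigma$.

### 5.2 The constraint equations

**Proposition 5.2.** *For each $r\ge4$ there is $C$ with the following property. For large $N$ and small $\varepsilon$, there are smooth data $z$ on $\Sigma_0$ which satisfy the vacuum constraints near $S'$ and obey $\|z-\hat z\|_{H^r}\le\varepsilon^{N-C}$.*

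*Proof.* Let $\nu$ be the unit normal and $\Phi=\mathrm{Ein}(\nu,\cdot)$ the constraint map. Let $L$ be its linearisation at $\hat z$. The formal adjoint $L^*$ acts on $\xi=\xi^\perp\nu+\xi^\parallel$. Put
$$K_1\xi=\mathcal L_{\xi^\parallel}\hat q+2\xi^\perp\hat{\mathsf k},\qquad K_2\xi=\mathrm{Hess}_{\hat q}\,\xi^\perp+\mathcal L_{\xi^\parallel}\hat{\mathsf k}-\xi^\perp\big(\mathrm{Ric}(\hat q)+(\mathrm{tr}\,\hat{\mathsf k})\hat{\mathsf k}-2\hat{\mathsf k}^2\big).$$
These are the Killing initial data operators. The classical formula for $L^*$ [24, 27] relates $L^*\xi$ and $(K_1\xi,K_2\xi)$ by an invertible algebraic transformation, up to terms linear in $\Phi(\hat z)\otimes\xi$. All its coefficients are tame.

Give $\xi^\perp$ and $\xi^\parallel$ the orders $2$ and $1$. The Douglis–Nirenberg symbol of $L^*$ is then injective. Consequently
$$\mathcal M=LL^*+\zeta_1^2:\ H^{r+2}\times H^{r+1}\longrightarrow H^{r-2}\times H^{r-1}$$
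is elliptic, formally self-adjoint and non-negative. Its elliptic estimates have tame constants, as one sees by freezing coefficients on balls whose radius is a power of $\varepsilon$.

**Step 1: a pointwise estimate.** We claim that
$$\|\xi\|_{L^\infty}\le\varepsilon^{-C}\big(\|L^*\xi\|_{C^1}+\|\zeta_1\xi\|_{C^1}\big). \tag{5.3}$$
Extend $\xi$ to a vector field $X$ such that $\pi=\mathcal L_X\hat g$ satisfies $\pi(\nu,\cdot)=0$ in Gaussian coordinates about $\Sigma_0$. The Gauss and Riccati equations give, on $T\Sigma_0$,
$$\pi=K_1\xi,\qquad\tfrac12\mathcal L_\nu\pi=K_2\xi+\xi^\perp\mathrm{Ric}(\hat g).$$
Thus $\hat\nabla\pi$ is controlled on $\Sigma_0$ by the 1-jet of $L^*\xi$, with tame constants, up to terms linear in $(X,\hat\nabla X)$.

The coefficients of these last terms are bounded. Inside the tube they are tame multiples of $\mathrm{Ric}(\hat g)$ and its first derivatives, hence $O(\varepsilon^{N-C})$. Outside the tube, both $\hat g$ and $\Sigma_0$ are uniformly smooth.

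Now use the identity
$$\hat\nabla_\alpha\hat\nabla_\beta X_\gamma=\hat R_{\gamma\beta\alpha\mu}X^\mu+\tfrac12\big(\hat\nabla_\alpha\pi_{\beta\gamma}+\hat\nabla_\beta\pi_{\alpha\gamma}-\hat\nabla_\gamma\pi_{\alpha\beta}\big).$$
Along a curve in $\Sigma_0$, it is a linear ODE for the vector $X$ and the endomorphism $\hat\nabla X$. By Section 2.3, its coefficients are bounded with respect to $\mathfrak e$. Its source is a tame multiple of $\|L^*\xi\|_{C^1}$. On $\mathcal O$, the 1-jet of $X$ is controlled by $\|\zeta_1\xi\|_{C^1}$. Grönwall's inequality along the curves of Lemma 5.1(b) costs a factor $e^{C|\log\varepsilon|}$ and proves (5.3).

**Step 2: invertibility.** Let $\theta$ be the lowest eigenvalue of $\mathcal M$, and let $\xi$ be an $L^2(\hat q)$-normalised eigenfunction. Suppose $\theta\le1$. Elliptic regularity makes each Sobolev norm of $\xi$ tame, and
$$\|L^*\xi\|_{L^2(\hat q)}^2+\|\zeta_1\xi\|^2_{L^2(\hat q)}=\theta .$$
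Interpolating between $L^2$ and $H^6$, and using $H^3\subset C^1$, bounds the right side of (5.3) by $\varepsilon^{-C}\theta^{1/4}$. Hence $\theta\ge\varepsilon^C$, and $\mathcal M^{-1}$ has tame norm.

**Step 3: the nonlinear equation.** We solve
$$\Phi(\hat z+L^*\xi)+\zeta_1^2\xi=(1-\zeta)\Phi(\hat z).$$
This has the form $\mathcal M\xi=-\zeta\Phi(\hat z)+\mathcal Q(\xi)$, where $\mathcal Q$ is smooth and quadratically small between the spaces above, with tame constants. The source is $O(\varepsilon^{N-C})$. For large $N$, the contraction principle gives a solution of size $O(\varepsilon^{N-C})$. It is smooth by elliptic regularity. Take $z=\hat z+L^*\xi$. ∎

## 6 The energy estimate

**Proposition 6.1.** *Let $G$ be a Lorentzian metric with $|G-\rho^{-2}g|_{\mathfrak e}\le|\log\varepsilon|^{-2}$ and $|DG|_{\mathfrak e}\le C_0$. Suppose a smooth tensor field $W$ satisfies*
$$|G^{\mu\nu}D_\mu D_\nu W|_{\mathfrak e}\le C_0\big(|W|_{\mathfrak e}+|DW|_{\mathfrak e}\big)+\mathsf F$$
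*between $\Sigma_0$ and $\Sigma_s$, where $s\le s_1$ and $\mathsf F$ is a constant. Put $e=|W|_{\mathfrak e}^2+|DW|_{\mathfrak e}^2$. Then*
$$\int_{\Sigma_s}e\le\varepsilon^{-C}\Big(\int_{\Sigma_0}e+\mathsf F^2\Big),$$
*where $C$ depends only on $C_0$, the rank of $W$ and the background.*

*Proof.* Using $\mathfrak e$ for the inner product on tensor fibres, define
$$\mathbb T_{\mu\nu}=\langle D_\mu W,D_\nu W\rangle-\tfrac12G_{\mu\nu}\big(G^{\alpha\beta}\langle D_\alpha W,D_\beta W\rangle+|W|^2\big),\qquad\mathbf j^\mu=-G^{\mu\nu}\mathbb T_{\nu\alpha}T^\alpha .$$
The vector $\mathbf j$ is future-directed and $G$-causal, with $|\mathbf j|_{\mathfrak e}\approx e$. Since $DG$, $DT$ and the curvature of $D$ are bounded,
$$\mathrm{div}_G\,\mathbf j\le C(e+\mathsf F^2).$$
Lemma 5.1(a) gives $\mathbf j\tau\ge ce$. For a sufficiently large fixed $A$ it follows that
$$\mathrm{div}_G\big(e^{-A\tau}\mathbf j\big)\le Ce^{-A\tau}\mathsf F^2 .$$
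Integrate between the two slices. The flux through a slice is the integral of $e^{-A\tau}\,\mathbf j\tau$ against the measure $\mathrm{vol}_G/d\tau$. This measure agrees with the fixed one up to tame factors, and $ce\le\mathbf j\tau\le\varepsilon^{-C}e$. Finally, $e^{As_1}$ is tame because $s_1=O(|\log\varepsilon|)$. ∎

## 7 Exact solutions and proof of main results

### 7.1 Proof of Theorem 3.2

Fix $r\ge\max(k+3,8)$. We take $N$ large in terms of the tame exponents, and then take $\varepsilon$ small.

Write $g_\varepsilon=\hat g+\rho^2w$, and introduce the gauge 1-form
$$\Upsilon_\alpha=(g_\varepsilon)_{\alpha\beta}\,g_\varepsilon^{\mu\nu}\big(\Gamma[g_\varepsilon]^\beta_{\mu\nu}-\Gamma[\hat g]^\beta_{\mu\nu}\big).$$
We solve the reduced equation
$$\mathrm{Ric}(g_\varepsilon)_{\alpha\beta}-\nabla^{g_\varepsilon}_{(\alpha}\Upsilon_{\beta)}=(1-\zeta)\,\mathrm{Ric}(\hat g)_{\alpha\beta}. \tag{7.1}$$
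Its left side is invariant under a common constant rescaling of the two metrics. With $G=\rho^{-2}g_\varepsilon$, Section 2.3 shows that it takes the form
$$G^{\mu\nu}D_\mu D_\nu w=\mathcal N(x,w,Dw)+2\zeta\,\mathrm{Ric}(\hat g). \tag{7.2}$$
Here $\mathcal N(x,0,0)=0$, and $\mathcal N$ is bounded with all derivatives, with respect to $\mathfrak e$, for small $(w,Dw)$.

Choose initial values inducing the data of Proposition 5.2, with the same lapse and shift as $\hat g$. Choose the normal derivatives of the lapse and shift so that $\Upsilon=0$ on $\Sigma_0$. Higher normal derivatives are determined by (7.2). All these operations have tame constants, so
$$\sum_{j\le r}\|D^jw\|_{L^2(\Sigma_0)}\le\varepsilon^{N-C}.$$

Local existence gives a smooth solution near $\Sigma_0$. Make the bootstrap assumption $|D^jw|_{\mathfrak e}\le\varepsilon$ for $j\le r-3$. Commute (7.2) with up to $r-1$ derivatives $D$. In each resulting product, at most one factor carries more than $r-3$ derivatives of $w$. Thus $W=(D^jw)_{j\le r-1}$ satisfies the hypothesis of Proposition 6.1, with $C_0$ independent of $N$ and $\mathsf F\lesssim\varepsilon^N$.

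That proposition and Sobolev embedding on the slices give
$$|D^jw|_{\mathfrak e}\le\varepsilon^{N-C}\le\varepsilon^3,\qquad j\le r-2. \tag{7.3}$$
This improves the bootstrap assumption. The solution therefore extends smoothly to $\Sigma_{s_1}$. Since $\varepsilon^3\le a^2\lambda\lesssim a^2\rho$, Theorem 4.4 and (7.3) imply (3.2).

Over $S'$, the right side of (7.1) vanishes. The constraints then give $\nabla\Upsilon=0$ on $\Sigma_0$ there, and the Bianchi identity gives a homogeneous linear wave equation for $\Upsilon$. Hence $\Upsilon=0$ and $\mathrm{Ric}(g_\varepsilon)=0$ in the domain of dependence of $S'\subset\Sigma_0$.

It remains to show that this domain contains the part of $K'$ between $\Sigma_0$ and $\Sigma_{s_1}$. Otherwise, along a sequence $\varepsilon\to0$, there would be past-directed $g_\varepsilon$-causal curves in the slab from $K'$ to $\mathbb R\times\partial S'$. Stop each curve at its first arrival, and keep only the part after its last exit from $K'$. These parts avoid a fixed neighbourhood of $\gamma$, outside which $g_\varepsilon\to g$ uniformly. Parametrised by $t$, they are uniformly Lipschitz. A subsequence converges to a past-directed $g$-causal curve from $K'$ to $\mathbb R\times\partial S'$, contradicting (5.1). ∎

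### 7.2 Proof of Theorem 3.3

Fix $R$, and work on a compact set in the variables $(v,U,Y)$ whose interior contains the aperture for $0\le v\le v_1$.

For a metric $\mathsf G$ close to $g_0$, let $\Theta(\mathsf G)$ be the curvature component $R(n,\bar m,n,\bar m)$ in its own Fermi coordinates and frame, constructed as in Section 3. By smooth dependence for ODEs, $\Theta$ is a $C^3$ map from a $C^8$-neighbourhood of $g_0$ to $C^0$. The construction commutes with scaling. Moreover, $\iota$ sends $(n,m)$ to $(n,-m)$. Thus
$$\Theta(\lambda^{-2}\sigma_\lambda^*g_\varepsilon)=\varepsilon^2\,\Psi_\varepsilon\circ\sigma_\lambda,\qquad\Theta(\iota^*\mathsf G)=\Theta(\mathsf G)\circ\iota .$$

**Step 1: the linear term.** Give $\ell,m,n$ the weights $0,1,2$. A curvature component of $g_\lambda$ of total weight $j$ is $O(\lambda^{j-2})$. In particular $\Theta(g_\lambda)=O(\lambda^4)$.

Put $H=H_0+\lambda H_1$. When we differentiate $\Theta$ at $g_\lambda$ in the direction $H$, the variations of the frame and of the coordinates multiply background components of weight at least $4$. By (3.1),
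$$\dot\Psi:=d\Theta_{g_\lambda}(H)=\Psi_0+\lambda\Psi_1+O(\lambda^2).$$

**Step 2: the nonlinear terms.** By Theorem 3.2,
$$\lambda^{-2}\sigma_\lambda^*g_\varepsilon=g_\lambda+aH+a^2Z,\qquad Z=O_*(1),\quad Z-\iota^*Z=O_*(\lambda)\quad\text{in }C^8 .$$
Taylor's formula gives
$$\Theta(g_\lambda+aH+a^2Z)=\Theta(g_\lambda)+a\dot\Psi+a^2\mathcal R(g_\lambda,H,Z).$$
The remainder $\mathcal R$ is $O_*(1)$, is Lipschitz in its arguments with constant $O_*(1)$, and commutes with $\iota^*$. Each of its arguments is even up to $O_*(\lambda)$. Its odd part is therefore $O_*(\lambda)$.

Since $\lambda^2\le a$, the function $\tilde\Psi=a^{-1}\varepsilon^2\Psi_\varepsilon\circ\sigma_\lambda$ satisfies
$$\tilde\Psi_{\rm even}=\Psi_0+O_*(a),\qquad\lambda^{-1}\tilde\Psi_{\rm odd}=\Psi_1+O_*(a+\lambda).$$

The projection $\Pi$ is bounded on $L^2$ and commutes with $\iota^*$ and with multiplication by $Y$. Only products of an even and an odd part contribute to the first moment in $Y$. Put $\psi_j^+=\Pi\Psi_j$ and $\psi_j^-=\Pi\overline{\Psi_j}$. Letting first $\varepsilon\to0$ and then $R\to\infty$, we obtain, uniformly in $v$,
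$$\varepsilon^{-1}X^\pm_{\varepsilon,R}\longrightarrow\frac{2\,\mathrm{Re}\int Y\,\overline{\psi_0^\pm}\,\psi_1^\pm\,dU\,dY}{\int|\psi_0^\pm|^2\,dU\,dY}. \tag{7.4}$$
Step 3 shows that the denominator is constant in $v$, hence non-zero.

**Step 3: the transport equations.** For any metric with a null frame, introduce the connection forms
$$\Omega=-g(\nabla n,\ell)+i\,g(\nabla e_1,e_2),\qquad\vartheta=g(\nabla n,\bar m).$$
Let $\mathsf C_j$ be the Newman–Penrose components of the Weyl tensor, so that $\mathsf C_j$ has weight $j+2$ and $\mathsf C_4=R(n,\bar m,n,\bar m)$.

In vacuum, the Weyl spinor satisfies Penrose's wave equation [28], in which $\Box\mathsf C_{ABCD}$ is a constant multiple of $\mathsf C_{(AB}{}^{EF}\mathsf C_{CD)EF}$. We take the component corresponding to $\mathsf C_4$, as in the derivation of Teukolsky's equation [29]. The quadratic term becomes a multiple of $\mathsf C_2\mathsf C_4-\mathsf C_3^2$. The corresponding component of $\nabla\mathsf C$ is $(d-2\Omega)\mathsf C_4$ plus a multiple of $\vartheta\,\mathsf C_3$. Differentiating once more gives
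$$(\nabla-2\Omega)^\mu(\nabla-2\Omega)_\mu\,\mathsf C_4=\mathcal E,$$
where every term of $\mathcal E$ contains two factors from $\vartheta,\mathsf C_2,\mathsf C_3,\mathsf C_4$ and their first derivatives. For a non-vacuum metric there are further terms, each containing the Ricci tensor or its derivatives.

The connection forms of the Fermi frame vanish on $\gamma$. Their exterior derivatives there are curvature components. For $g_\lambda$ we therefore have
$$\vartheta,\ \mathsf C_2,\ \mathsf C_3,\ \mathsf C_4=O(\lambda^2),\qquad\Omega=\lambda\,(b_A+iF_A)Y^A\,dv+O(\lambda^2).$$

Linearise the wave equation at $g_\lambda$ in the direction $H$, using the Fermi coordinates and frame of the varying metric. The linearised Ricci tensor is $O(\lambda^2)$. So are the variation of $\mathcal E$, and the variation of the operator applied to the background $\mathsf C_4$. The leading term of $\Omega$ is divergence-free for $g_0$, and $g_0^{-1}(dv,\cdot)=-\partial_U$. Hence
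$$\big(\Box_{g_\lambda}+4\lambda\,(b+iF)\cdot Y\,\partial_U\big)\dot\Psi=O(\lambda^2).$$

Expand $\Box_{g_\lambda}=\Box_0+\lambda\Box_1+O(\lambda^2)$. The operators $\Box_0,\Box_1$ are real and have polynomial coefficients, so they commute with $\Pi$ on $\mathcal P$. Applying $\Pi$ to the equation and to its complex conjugate gives
$$\Box_0\psi_0^\pm=0,\qquad\Box_0\psi_1^\pm=-(\Box_1+4b\cdot Y\partial_U)\psi_0^\pm\mp4iF\cdot Y\,\partial_U\psi_0^\pm, \tag{7.5}$$
with $\psi_0^\pm=\varphi_\pm$ and $\psi_1^\pm=0$ at $v=0$.

**Step 4: the displacement.** For a profile $\varphi\ne0$, let $\psi\in\mathcal P$ solve $\Box_0\psi=0$ with initial value $\varphi$. Let $\psi^{\rm sh},\psi^{\rm sp}\in\mathcal P$ have zero initial values and solve
$$\Box_0\psi^{\rm sh}=-(\Box_1+4b\cdot Y\partial_U)\psi,\qquad\Box_0\psi^{\rm sp}=-4iF\cdot Y\,\partial_U\psi .$$
By (7.5), $\psi_1^\pm=\psi^{\rm sh}\pm\psi^{\rm sp}$ when $\varphi=\varphi_\pm$. The contribution of $\psi^{\rm sh}$ to (7.4) is
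$$\Xi_\varphi(v):=\frac{2\,\mathrm{Re}\int Y\,\bar\psi\,\psi^{\rm sh}\,dU\,dY}{\int|\varphi|^2\,dU\,dY}. \tag{7.6}$$

At frequency $\omega$, the function $\psi^{\rm sp}_\omega$ is the derivative at $\theta=0$ of the solution $\psi_{\omega,\theta}$ of (4.1) with the additional potential $-2\theta F\cdot Y$ and initial value $\varphi_\omega$. Put $\mathsf y=\int Y|\psi_{\omega,\theta}|^2dY$. Ehrenfest's equations are exact for this Hamiltonian and give
$$\mathsf y''+Q\,\mathsf y=\frac{2\theta}\omega\,F\,\|\varphi_\omega\|_{L^2}^2 .$$
Since $\varphi_\omega$ is even, $\mathsf y(0)=\mathsf y'(0)=0$. By (3.3),
$$\mathsf y=2\theta\,\omega^{-1}\|\varphi_\omega\|_{L^2}^2\,\Delta .$$
Differentiate in $\theta$ and integrate in $\omega$. By Plancherel's theorem, the contribution of $\pm\psi^{\rm sp}$ to (7.4) is $\pm2\langle\omega^{-1}\rangle_\varphi\Delta$. ∎

## Appendix A. Parabolic symbols

**Lemma A.1.** *Let $h$ be a family of covariant tensors of rank at most two, and let $p\ge0$ be an integer.*

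(a) *If $h\in\mathcal A^p$, then $\chi h\in|\log\varepsilon|S^p$.*

(b) *If $h\in S^p$, then $(1-\chi)h\in S^\infty$, and $\partial^\alpha h_I$ is bounded whenever $\langle\alpha\rangle+\langle I\rangle<p$. If all these derivatives vanish on $\gamma$, then $\chi h\in|\log\varepsilon|\mathcal A^p$.*

*Proof.* Put $p'=p-\langle I\rangle\ge-4$.

(a) A dyadic partition of unity in $\rho$ gives
$$\chi h_I=\sum_{\lambda\lesssim s\lesssim1}s^{p'}f_s(v,u/s^2,y/s),$$
where $s$ is dyadic and the $f_s$ are bounded in $C_c^\infty$ in the last three variables. A derivative of weight $j$ of the Fourier transform is bounded by
$$\sum_{\lambda\lesssim s\lesssim1}s^{p'+4+j}(1+s\Lambda)^{-N}$$
for every $N$. Summing gives (4.2), with a logarithm only when $p'+4+j=0$.

(b) A dyadic partition of unity in $\Lambda$ gives, for every $N$,
$$h_I=\sum_{s\le1}s^{p'}(1+\lambda/s)^{-N}f_s(v,u/s^2,y/s),$$
with $f_s$ bounded in the Schwartz space. Using the formula for $\rho$ on all of $\mathbb R^3$, we obtain
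$$|\partial^\alpha h_I|\lesssim\sum_{s\le1}s^{p'-\langle\alpha\rangle}(1+\rho/s)^{-N}.$$
This proves the assertion away from $\gamma$. Near $\gamma$, the sum is $O(\rho^{p'-\langle\alpha\rangle})$, $O(|\log\varepsilon|)$ or $O(1)$, according as $p'-\langle\alpha\rangle$ is negative, zero or positive.

If the derivatives with $\langle\alpha\rangle<p'$ vanish on $\gamma$, integrate from $\gamma$, first in $y$ and then in $u$, and use descending induction on $\langle\alpha\rangle$. The only negative power that occurs is harmless, since $\int_0^{|u|}\rho^{-1}du'\lesssim\rho$. ∎

**Lemma A.2.** *Statements (S1)–(S3) hold.*

*Proof.* On the Fourier side,
$$\Box_0=-2i\mu\,\partial_v-|\eta|^2+\mu^2Q_{AB}\partial_{\eta_A}\partial_{\eta_B}.$$

*The class $J$.* If $\psi\in J^p$, Taylor's formula at $\mu=0$ improves (4.2) by any power of $(1+|\mu|)/\Lambda^2$. The part of $\psi$ with $|\mu|\le2$ therefore lies in $S^\infty$. Modulo $S^\infty$, the elements of $J^p$ are precisely those of the form
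$$\hat\psi=|\mu|^{-(p+4)/2}\,\phi\big(v,\mu,\eta/|\mu|^{1/2}\big),$$
where $\phi$ is supported in $|\mu|\ge1$ and every $(1+\varepsilon|\mu|)^N(\mu\partial_\mu)^j\partial_v^i\phi(v,\mu,\cdot)$ is bounded in the Schwartz space. Division by $i\mu$ proves (S3).

In the variable $\eta'=\eta/|\mu|^{1/2}$, the operator becomes
$$\Box_0=|\mu|\big(-2i\,\mathrm{sgn}(\mu)\,\partial_v-|\eta'|^2+Q_{AB}\partial_{\eta'_A}\partial_{\eta'_B}\big).$$
The bracket is a Schrödinger operator with a quadratic Hamiltonian independent of $|\mu|$. Duhamel's formula shows that $\Box_0:J^{p+2}\to J^p$ is surjective modulo $S^\infty$.

*Taylor series at $\mu=0$.* For $\psi\in S^p$, the coefficient $\psi_j=\frac1{j!}\partial_\mu^j\hat\psi|_{\mu=0}$ is a symbol in $\eta$ of order $-p-4-2j$, with the additional factor $(1+\lambda|\eta|)^{-N}$.

Conversely, every such sequence is attained for $|\eta|\ge2$ by an element of $S^p$. Take
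$$\hat\psi=(1-\chi'(|\eta|))\sum_j\chi'\big(R_j\mu/|\eta|^2\big)\,\mu^j\psi_j,$$
where $\chi'\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$, and $R_j\to\infty$ sufficiently fast. A seminorm of the $j$-th term involving $i$ derivatives in $\mu$ is $O(R_j^{i-j})$, so the series converges in $S^p$.

The Taylor coefficients of $f=\Box_0\psi$ are
$$f_j=-|\eta|^2\psi_j-2i\,\partial_v\psi_{j-1}+Q_{AB}\partial_{\eta_A}\partial_{\eta_B}\psi_{j-2}. \tag{A.1}$$
Given $f\in S^p$, solve this recursion for $|\eta|\ge1$. The $\psi_j$ have order $-p-6-2j$. The summation above gives $\psi\in S^{p+2}$ with $\Box_0\psi-f\in J^p$. The first part of the proof removes this error, which proves (S1).

Under the hypothesis of (S2), each $f_j$ has order $-p-5-2j$. By (A.1) and induction, $\psi_j$ has order $-p-7-2j$. There is therefore $\psi''\in S^{p+3}$ with the same Taylor coefficients for $|\eta|\ge2$, and $\psi-\psi''\in J^{p+2}$. ∎
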